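# On the rectifiability of multi-operator elliptic measure from one side

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that mutual absolute continuity of elliptic measures forces rectifiability even when all the measures come from the same side of the boundary. For each class of NTA domains in $\mathbb R^n$ we exhibit $n$ constant coefficient operators whose elliptic measures overlap exactly on the cone points, where they are equivalent to surface measure. No $n-1$ operators have this property. For sufficiently flat boundaries we determine all the finite families that have it: they are those whose symbols have no common complex zero. On planar quasidiscs, any two non-proportional operators suffice. The proofs rest on a reduction to the obstacle problem and on a square function estimate.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Reduction to a flat ball. 4. Free boundary interpretation of the blow-ups. 5. A square function estimate at flat points. 6. Proofs of the main theorems.

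## 1. Introduction

### 1.1. The one-sided setting and new results

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded NTA domain. Let $L_j=\operatorname{div}(A_j\nabla\,\cdot)$ be finitely many operators with constant, symmetric, positive definite coefficients, and let $\omega_j$ be their elliptic measures in $\Omega$. On a Lipschitz boundary all these measures have the same null sets. We ask for the converse: if they have the same null sets on a part of the boundary, must that part be rectifiable?

This is the multi-operator form of Bishop's two-phase problem with the second phase removed. Neither surface measure nor an exterior elliptic measure appears in the hypothesis, so the question has no counterpart for a single operator.

We call $x\in\partial\Omega$ a *cone point*, and write $x\in\mathcal C$, if some truncated open cone with vertex $x$ lies in $\Omega$ and the opposite cone lies in $\Omega^e:=\mathbb R^n\setminus\overline\Omega$. Our main result is the following.

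**Theorem 1.1.** *Given $n\geq2$ and $M>1$, there is $\lambda_0$ with the following property. Let $\lambda\ge\lambda_0$ and*
$$L_0=\Delta,\qquad L_j=\Delta+(\lambda^2-1)\,\partial_j^2\quad(1\le j\le n-1).$$
*Then the boundary of every bounded $(M,R_0)$-NTA domain splits as $\partial\Omega=\mathcal C\sqcup S_0\sqcup\dots\sqcup S_{n-1}$, where*

1. *$\mathcal C$ is $(n-1)$-rectifiable, and $\omega_j\ll\mathcal H^{n-1}\ll\omega_j$ on $\mathcal C$ for every $j$;*
2. *$\omega_j(S_j)=0$ for every $j$.*

*The number of operators is optimal. There is $M_n$ such that any $n-1$ constant coefficient operators fail to give such a decomposition for some NTA domain with constant $M_n$.*

Thus, if $\omega_0,\dots,\omega_{n-1}$ are mutually absolutely continuous on $E$, then almost every point of $E$ is a cone point and the measures are rectifiable on $E$. In particular, harmonic measure is carried by $\mathcal C$ if and only if $\omega_0\ll\omega_j$ for $1\le j\le n-1$.

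The number $n$ has an algebraic origin. Consider the condition
$$\text{there is no }\zeta\in\mathbb C^n\setminus\{0\}\text{ with }A_j\zeta\cdot\zeta=0\text{ for all }j, \tag{1.1}$$
where the product is bilinear. This is the $\mathbb C$-ellipticity condition from the theory of coercive inequalities [Sm]. It holds for generic families of $n$ operators and fails for every family of $n-1$. At flat points it is the exact criterion. Below, $\Theta(x,r)$ is the bilateral flatness of $\partial\Omega$, see Section 2.1.

**Theorem 1.2.** *Let $L_1,\dots,L_k$ be constant coefficient operators as above.*

1. *Suppose (1.1) holds. For every $M$ there is $\delta>0$ with the following property. If $\Omega$ is a bounded $(M,R_0)$-NTA domain and $\omega_1,\dots,\omega_k$ are mutually absolutely continuous on $E$, then $\omega_1$-almost every $x\in E$ with $\limsup_{r\to0}\Theta(x,r)\le\delta$ is a cone point.*
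2. *Suppose (1.1) fails. For every $\delta>0$ there are a bounded NTA domain with constant $M_n$ and a non-empty relatively open $E\subset\partial\Omega$ such that the $\omega_j$ are comparable on $E$, $\limsup_{r\to0}\Theta(x,r)\le\delta$ on $E$, and $\omega_j(E\cap\mathcal C)=0$.*

In the plane, neither flatness nor strong anisotropy is needed.

**Theorem 1.3.** *Let $\Omega\subset\mathbb R^2$ be a bounded quasidisc, and suppose $A_1,A_2$ are not proportional. Then $\omega_1$ and $\omega_2$ are mutually absolutely continuous on $\mathcal C$ and mutually singular on $\partial\Omega\setminus\mathcal C$.*

**Remark 1.4.** Some thickness of the exterior is necessary. Let $\Omega$ be a disc minus the middle-thirds Cantor set $K\subset\mathbb R$. Each operator becomes a multiple of $\Delta$ under a linear map fixing $\mathbb R$ pointwise. Hence all the elliptic measures are equivalent on $K$, although $K$ has zero length.

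**Remark 1.5.** The threshold $\lambda_0$ depends on $M$. For $n\geq 3$, we do not know whether a family satisfying (1.1) gives the decomposition for all NTA domains at once. We do not treat variable coefficients.

### 1.2. Motivating background and history

In dimensions $n\ge3$, Wolff [Wo] constructed NTA domains whose harmonic measure has dimension different from $n-1$. Two hypotheses are known to exclude this behavior, and both were proposed by Bishop [Bi].

The first compares harmonic measure with $\mathcal H^{n-1}$. Absolute continuity on a set of finite $\mathcal H^{n-1}$ measure implies rectifiability [AHM+].

The second compares the harmonic measures of two disjoint domains. Kenig, Preiss and Toro [KPT] obtained flat tangents and dimension $n-1$ for NTA domains. Azzam, Mourgoglou, Tolsa and Volberg [AMT, AMTV] proved rectifiability. For a single variable coefficient operator, see [AM, MMP].

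Our starting point is the work of Goering and Skorobogatova [GS], who put a different operator on each side of an NTA boundary. They show that mutual absolute continuity gives flat tangents and dimension $n-1$, and they conjecture rectifiability in that setting. Their blow-ups solve a two-phase problem with a comparison principle, and a ball touching from one side produces a flat point. When the measures come from the same side, both tools are lost. Theorem 1.2(2) shows that even flatness of tangents can then fail.

Elliptic measures of one domain have mostly been compared through perturbation theory [FKP, AHMT], where the coefficients agree at the boundary in a Carleson measure sense. Our coefficients differ by a fixed amount everywhere. We are not aware of an earlier published rectifiability theorem in this regime.

### 1.3. Overview of the proofs and structure of the article

Fix a direction $e$ and compare $\Delta$ with an operator that diffuses much faster along $e$. The proof of Theorem 1.1 has three steps.

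1. Suppose a line parallel to $e$ passes from a ball in $\Omega^e$ to a ball in $\Omega$. If the two measures nearly agree, there is a much smaller ball in which the boundary is flat and transversal to $e$ (Section 3).
2. Below that scale the fast measure projects along $e$ to nearly a multiple of Lebesgue measure. Harmonic measure then does too. Integrating the Green function along $e$, as in Baiocchi's transformation, gives a solution of the obstacle problem. Its rigidity confines the gradient of the Green function to a neighborhood of a sphere. A harmonic vector field with values near a sphere is nearly constant, and this produces many cone points (Section 4).
3. If the hypothesis of step 1 fails at all small scales for $n-1$ coordinate directions, the point is already a cone point (Section 6).

Theorem 1.2 is proved independently in Section 5. Condition (1.1) lets us match the Cauchy data of a Newtonian kernel on a hyperplane by a sum of solutions of the different equations. The mismatch is quadratic in the distance to the hyperplane, and can be absorbed.

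The blow-up method comes from [KT, KPT, GS]. The touching ball argument adapts Caffarelli's lemma on linear growth [CS, Lemma 11.17]. Absorbing quadratic errors on flat sets is in the spirit of [To]. The coefficients $\alpha$ in Section 5 are variants of those in [ADT, Or] and of Wilson's intrinsic square function [Wi].

## 2. Preliminaries

### 2.1. Notation and conventions

We write $B_r=B(0,r)$, and $B'(y,r)$, $B'_r$ for balls in $\mathbb R^{n-1}$. For $x\in\partial\Omega$, let $\Theta(x,r)$ be the infimum, over hyperplanes $P\ni x$, of $r^{-1}$ times the Hausdorff distance between $\partial\Omega\cap \overline B(x,r)$ and $P\cap \overline B(x,r)$. Green functions are extended by zero, so that $Lu=\omega$ away from the pole.

### 2.2. NTA domains and elliptic measure

We use the definition of Jerison and Kenig [JK]. Both $\Omega$ and $\Omega^e$ satisfy the corkscrew condition, and $\Omega$ satisfies the Harnack chain condition, with constant $M$ at scales below $R_0$. Interior corkscrew points are denoted by $X_{x,r}$.

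The following facts hold for $x\in\partial\Omega$ and $r$ small compared with $R_0$ and the distance to the pole. The constants depend on $n$, $M$ and the operator. See [JK] for (E1) and (E2), and [KT] for (E3).

**(E1)** $\omega(B(x,2r))\lesssim\omega(B(x,r))$.

**(E2)** $u(X_{x,r})\approx\sup_{B(x,r)}u\approx r^{2-n}\omega(B(x,r))$. Positive solutions vanishing on a surface ball decay there at a Hölder rate and satisfy the boundary Harnack principle.

**(E3)** Consider NTA domains with fixed $M$ and $0\in\partial\Omega$, with $R_0$ and the poles tending to infinity, and with $\omega(B_1)\approx1$ after multiplying $u$ and $\omega$ by a constant. Along a subsequence, the domains, their exteriors and their boundaries converge locally to those of an unbounded NTA domain $\Omega_\infty$. Moreover $u\to u_\infty$ locally uniformly and $\omega\rightharpoonup Lu_\infty$. The function $u_\infty$ is a positive solution in $\Omega_\infty$ and vanishes elsewhere.

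We also use Dahlberg's theorem [Da]: on a Lipschitz domain, harmonic measure and surface measure are $A_\infty$-equivalent, with constants depending on the Lipschitz character.

**Lemma 2.1.** *The set $\mathcal C$ is $(n-1)$-rectifiable, and each constant coefficient elliptic measure is equivalent to $\mathcal H^{n-1}$ on it. At $\mathcal H^{n-1}$-a.e. $x\in\mathcal C$ we have $\Theta(x,r)\to0$.*

*Proof.* Cover $\mathcal C$ by countably many small compact sets $K$, on each of which one pair of cones works. Taking unions of these cones, we find Lipschitz domains $\Omega'\subset\Omega\subset\Omega''$ whose boundaries contain $K$. The maximum principle and Dahlberg's theorem, after a linear change of variables, give the equivalence. At a.e. point of $K$ both Lipschitz boundaries are differentiable, and $\partial\Omega$ lies between them. ∎

**Lemma 2.2.** *Let $D_k=\{|y|<R,\ G_k(y)<t<\ell(y)+1\}$, where $R\geq 3$ is fixed and the $G_k$ are uniformly Lipschitz and converge uniformly to a linear function $\ell$. Let $\sigma_k$ be the harmonic measure of $D_k$ with pole $X_0=(0,\frac12)$. If $f_k$ are uniformly bounded harmonic functions in $D_k$ with $\int|f_k|^2d\sigma_k\to0$, then*
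$$\sup_{0<r<1/2}|f_k(y,G_k(y)+r)|\to0\quad\text{in Lebesgue measure on }B'_{R-1}.$$

*Proof.* The supremum is bounded by a constant times the $\sigma_k$-maximal function of the boundary values [JK]. Apply the maximal theorem and Dahlberg's theorem. ∎

### 2.3. The obstacle problem

**Theorem 2.3** ([Ca, We]; see [PSU, Chapters 3 and 5]). *Let $W\ge0$, $W\not\equiv0$, solve $\Delta W=a\mathbf 1_{\{W>0\}}$ in $\mathbb R^n$, with $a>0$. If $\{W=0\}$ contains an open cone, then $W=\frac a2\big((X\cdot\nu-c)^+\big)^2$ for some unit vector $\nu$ and some $c\in\mathbb R$.*

Indeed, the cone forces the blow-down to be a half-space solution. Its Weiss energy is the smallest possible at a free boundary point, so the energy of $W$ is constant in the radius and $W$ equals its blow-down.

## 3. Reduction to a flat ball

In Sections 3 and 4 we write $x=(x',t)$, $e=e_n$ and $L=\Delta_{x'}+\lambda^2\partial_t^2$. We say that $\Omega$ is *$\kappa$-transversal to $e$ in $B(x,r)$* if this ball contains two balls of radius $\kappa r$, one in $\Omega$ and one in $\Omega^e$, with centers on a line parallel to $e$.

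**Proposition 3.1.** *Given $M$ and $\kappa$, there is $\lambda_0$ such that each $\lambda\ge\lambda_0$ admits $\gamma>0$ with the following property. Let $\Omega$ be $(M,1/\gamma)$-NTA, with $0\in\partial\Omega$, and $\kappa$-transversal to $e$ in $B_1$. Let $\omega,\omega'$ be positive multiples of the elliptic measures of $\Delta,L$, with poles outside $B_{1/\gamma}$. If*
$$\omega(B_1)=1,\qquad|\omega-\omega'|(B_{\lambda^2})\le\gamma,$$
*then $\omega(\mathcal C\cap B_2)\ge\gamma$.*

We argue by contradiction, and so work under the following assumption until the end of Section 4.

**Assumption 3.2.** There is a sequence $\lambda\to\infty$, with $\gamma$ tending to zero faster than every power of $\lambda$, and domains satisfying the hypotheses for which $\omega(\mathcal C\cap B_2)<\gamma$.

Implicit constants depend only on $n,M,\kappa$. The symbol $o(1)$ refers to this sequence, and we pass to subsequences freely. After a reflection,
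$$B((y_0,t^-),\kappa)\subset\Omega^e\cap B_1,\qquad B((y_0,t^+),\kappa)\subset\Omega\cap B_1,\qquad t^-<t^+.$$
Let $u,v$ be the multiples of the Green functions with $\Delta u=\omega$ and $Lv=\omega'$. Set
$$S(x',t)=(x',t/\lambda),\qquad V(x',s)=\lambda\,v(x',\lambda s).$$
Then $V\ge0$ is subharmonic away from the pole, and $\Delta V=S_\#\omega'$. We apply (E1)–(E3) only to $u$ and $\omega$. For $V$ we use the next lemma, whose constants do not depend on $\lambda$.

**Lemma 3.3.** (a) *If $f\ge0$ is continuous and subharmonic in $B_{4\rho}$ and vanishes on a ball of radius $\eta\rho$ in $B_{2\rho}$, then*
$$\sup_{B_{2\rho}}f\lesssim\eta^{-n}\rho^{2-n}\Delta f(B_{4\rho}).$$

(b) *Suppose $\Omega^e$ contains the cylinders $B'(y,2\rho)\times(t_i-\rho,t_i+\rho)$, $i=1,2$, and $z=(y,t)\in\partial\Omega$ with $t_1<t<t_2$. Put $h=(t_2-t_1)/\lambda$ and $Q=B'(y,2\rho)\times[t_1/\lambda,t_2/\lambda]$. If $Q$ avoids the pole of $V$, then*
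$$\omega'(B(z,\rho/2))\lesssim h\rho^{n-3}e^{-c\rho/h}\sup_QV.$$

*Proof.* (a) In $B_{3\rho}$ write $f$ as a non-negative harmonic function minus a Green potential. The potential has integral $\lesssim\rho^2\Delta f(B_{4\rho})$. Average over the ball where $f=0$ and apply Harnack's inequality.

(b) The function $V$ vanishes near the top and bottom of $Q$. Compare it with harmonic functions of the form $\cos(\pi(s-s_0)/2h)\sum_i\cosh(\pi(x_i-y_i)/2h)$, where $s_0$ is the middle height of $Q$. This gives $V\lesssim e^{-c\rho/h}\sup_QV$ over $B'(y,\rho)$. Now test $\Delta V$ in $Q$ against a cutoff function of $x'$ alone. ∎

**Lemma 3.4.** *Let $T=\lambda/(\log\lambda)^2$. For large $\lambda$, the column $B'(y_0,\kappa/4)\times[t^+,T]$ lies in $\Omega$. Moreover, if $x\in\partial\Omega$, $|x'-y_0|<\kappa/8$ and $t^-<x_n<t^+$, then*
$$\omega(B(x,r))\lesssim(\log\lambda)^{2n}\,r^{n-1}\qquad\text{for }\lambda^{-1}\le r\le\lambda^{-1/5}. \tag{3.1}$$

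*Proof.* The function $V$ vanishes on a ball of radius $\kappa/\lambda$. By Lemma 3.3(a) and (E1),
$$\sup_{B_4}V\lesssim\lambda^n\omega'(B_{8\lambda})\le\lambda^C.$$
Suppose a point of the column is not in $\Omega$. The corkscrew condition gives an exterior ball of radius $\approx1$ within distance $\kappa/4$ of it. Let $y$ be the projection of its center. The vertical line over $y$ contains a boundary point $z$ with $t^-<z_n<t^+$. Lemma 3.3(b) applies with $\rho\approx1$ and $h\lesssim(\log\lambda)^{-2}$, and gives $\omega'(B(z,\rho/2))\to0$. But $\omega(B(z,\rho/2))\gtrsim1$ by (E1), a contradiction.

Over $B'(y_0,\kappa/4)$, replace $V$ by zero below the height $t^-/\lambda$. The resulting function $V^\flat$ is subharmonic for $s<T/\lambda$, with Riesz mass at most $\omega'(B_2)\lesssim1$. It vanishes for $s\le-1/\lambda$. Take $\rho=(\log\lambda)^{-2}/10$. Lemma 3.3(a) gives $V^\flat\lesssim\rho^{2-n}$ on $B(Sx,2\rho)$, and a barrier in a half-ball then gives
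$$V^\flat\lesssim\rho^{1-n}(s+1/\lambda)^+\quad\text{on }B(Sx,\rho).$$
Testing against a cutoff, we get $\omega'(B(x,r))\le\Delta V^\flat(B(Sx,r))\lesssim\rho^{1-n}r^{n-1}$. The same bound follows for $\omega$. ∎

**Lemma 3.5.** *There are points $x\in\partial\Omega$ as in Lemma 3.4, radii $r_1\in[\lambda^{-1/2},\lambda^{-1/4}]$, and a unit vector $\nu$ with $\nu\cdot e\gtrsim1$, such that $(\Omega-x)/r_1$ converges to $\{X\cdot\nu>0\}$. If $\ell$ is the linear function with graph $\nu^\perp$, then for every fixed $R$,*
$$(\Omega-x)/r_1\supset\{|X'|<R,\ \ell(X')+o(1)<X_n<R\lambda\}. \tag{3.2}$$

*Proof.* Lower the paraboloid $t=\tau+128\kappa^{-2}|x'-y_0|^2$ from $\tau=t^+$ until it first touches $\partial\Omega$ within $B'(y_0,\kappa/4)\times(t^-,T]$. Contact occurs for some $\tau>t^-$, at a point $x$ with $|x'-y_0|<\kappa/8$ and $x_n<t^+$. The part of this cylinder above the paraboloid lies in $\Omega$. The upward normals $\nu_\lambda$ at $x$ converge to some $\nu$ with $\nu\cdot e\gtrsim1$. This proves (3.2) for any $r_1$ in the stated range.

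There is a ball $B\subset\Omega$ of radius $\approx1$ tangent to the paraboloid at $x$. Let $w$ be the radial harmonic function in $B\setminus\frac12B$ which is positive there, vanishes on $\partial B$, and has $|\nabla w|=1$ on $\partial B$. For small $r$ put
$$m(r)=\inf_{B\cap B(x,r)}u/w,\qquad\theta(r)=r^{1-n}\omega(B(x,r)).$$
The function $m$ is non-increasing. The maximum principle and (E2) give $1\lesssim m(r)\lesssim\theta(r)$. The interval $[\lambda^{-1/2},\lambda^{-1/4}]$ contains $\gtrsim\log\lambda$ dyadic radii. So (3.1) shows that one of them, $r_1$, satisfies $m(r_1/2)\le(1+o(1))m(r_1)$.

The function $u-m(r_1)w$ is non-negative and harmonic in $B\cap B(x,r_1)$. By Harnack's inequality and the Hopf lemma, its value at $x+r_1\nu_\lambda/4$ is
$$\lesssim r_1\big(m(r_1/2)-m(r_1)\big)=o(r_1\theta(r_1)).$$
Apply (E3) at $(x,r_1)$. We find that $u_\infty$ is a multiple of $X\cdot\nu$ on a half-ball, hence on all of the connected set $\Omega_\infty$. Since $\Omega_\infty$ contains $\{X\cdot\nu>0\}$ and $u_\infty>0$ on $\Omega_\infty$, the two sets are equal. ∎

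## 4. Free boundary interpretation of the blow-ups

### 4.1. Good scales

Rescale so that $x=0$ and $r_1=1$. Multiply $u,v,\omega,\omega'$ by a common constant so that
$$u\to(p\cdot X)^+,\qquad p=(\nu\cdot e)\nu.$$
Then $|p|^2=p\cdot e$, and the limit of $\omega$ projects along $e$ to Lebesgue measure. By (E1), the normalization has changed the measures by at most a power of $\lambda$.

Let $R=R_\lambda\to\infty$ slowly, and set
$$Z=\{|x'|<2R,\ \ell(x')-1<t<2R\lambda\},\qquad\Sigma=\partial\Omega\cap Z.$$
By Lemma 3.5, $\Sigma$ lies within $o(1)$ of the graph of $\ell$. The part of $Z$ above this thin layer is in $\Omega$, and the part below is in $\Omega^e$. We also have $|\omega-\omega'|(\Sigma)\le\varepsilon^2$ for some positive $\varepsilon=o(1)$. Replace $v$ by zero below $Z$. Then $V$ is subharmonic in $\{|x'|<2R,\ s<2R\}$, with Riesz measure $S_\#(\omega'|_\Sigma)$.

Write $\Sigma(y,r)=\{z\in\Sigma:|z'-y|<r\}$ and $H=2|\nabla\ell|+1$. Let $g(y)$ be the largest $t$ with $(y,t)\in\Sigma$. For $y\in B'_5$ and $0<r\le R$, call $(y,r)$ *good* if

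- **(G1)** the oscillation of $t$ on $\Sigma(y,r)$ is at most $Hr$;
- **(G2)** $\frac12|B'_r|\le\omega(\Sigma(y,r))\le2|B'_r|$;
- **(G3)** $|\omega-\omega'|(\Sigma(y,r))\le\varepsilon|B'_r|$.

Define
$$d(y)=\inf\{r:(y,r')\text{ is good for all }r'\in[r,R]\},\qquad d_*(y)=\inf_{y_1\in B'_5}\big(d(y_1)+|y-y_1|\big).$$
If $R$ grows slowly enough, then $\sup d\to0$. By (G1), every $z\in\Sigma(y,R)$ satisfies
$$|z_n-g(y)|\le H\max\{d(y),|z'-y|\}. \tag{4.1}$$
In particular, $(y,g(y))$ is a cone point whenever $d(y)=0$.

**Lemma 4.1.** *Let $y=y_\lambda\in B'_4$ and $r=r_\lambda\in(0,10]$ satisfy $d_*(y)\lesssim r$, and put $z=(y,g(y))$. Along a subsequence there are $a\in[\frac12,2]$ and a unit vector $\nu_\infty$ with $\nu_\infty\cdot e\gtrsim1$ such that, with $q=a(\nu_\infty\cdot e)\nu_\infty$,*
$$\frac{V(Sz+rX)}r\to aX_n^+,\qquad\frac{u(z+rX)}r\to(q\cdot X)^+,\qquad\frac{\omega(\Sigma(y,r))}{|B'_r|}\to a,$$
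*and $(\Omega-z)/r\to\{X\cdot\nu_\infty>0\}$. If $r$ stays away from zero, then $a=1$ and $q=p$.*

*Proof.* Choose $y_1$ with $d(y_1)+|y-y_1|\lesssim r$, and use (G1)–(G3) at $y_1$. We rescale as in the statement, dividing the measures by $r^{n-1}$. On any fixed ball, the rescaled $V$ vanishes for $X_n<-C/\lambda$ and is harmonic for $X_n>C/\lambda$. Its Riesz mass in $B_\rho$ is $\lesssim\rho^{n-1}$ for $\rho\ge1$.

Lemma 3.3(a) gives local bounds, and a half-ball barrier gives $V\le C(X_n+C/\lambda)^+$ locally. Thus $V$ converges locally uniformly to a non-negative function which is harmonic for $X_n>0$ and zero for $X_n\le0$. This function must be $aX_n^+$. Hence the projections of the rescaled $\omega'|_\Sigma$ and, by (G3), of $\omega|_\Sigma$ converge to $a\,dX'$. By (G2), $a\in[\frac12,2]$.

If $r$ stays away from zero, the remaining claims follow from our normalization. Suppose then that $r\to0$. By (G1), (G2) and (E1) we may apply (E3), obtaining $\Omega_\infty$, $u_\infty$ and $\mu=\Delta u_\infty$. By (4.1), the boundary $\partial\Omega_\infty$ lies in $\{|X_n|\le C(1+|X'|)\}$, with $\Omega_\infty$ above this set and $\Omega_\infty^e$ below it. The projection of $\mu$ is $a\,dX'$.

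No point of $\Omega_\infty^e$ lies vertically above a point of $\Omega_\infty$. Otherwise Lemma 3.3(b) would apply to the rescaled domains with $\rho$ fixed, $h=O(1/\lambda)$ and $V$ bounded. A surface ball of fixed size would then have $\omega'$-measure $o(1)$, contradicting (E1) and (G3).

It follows that $\Omega_\infty=\{X_n>f(X')\}$ for a function $f$, and that each vertical line meets $\partial\Omega_\infty$ in an interval. The boundary is porous, hence Lebesgue null, so almost all of these intervals are points. Therefore $\mu$ is the lift of $a\,dX'$ to the graph of $f$. In other words,
$$\Delta u_\infty=a\,\partial_n\mathbf 1_{\Omega_\infty}.$$
Now set $W(X)=\int_{-\infty}^{X_n}u_\infty(X',t)\,dt$. Then $W\ge0$, $\{W>0\}=\Omega_\infty$ and $\Delta W=a\mathbf 1_{\{W>0\}}$. The zero set contains an open cone and $0\in\partial\Omega_\infty$. Theorem 2.3 gives $W=\frac a2((X\cdot\nu_\infty)^+)^2$. Differentiating in $X_n$ completes the proof. ∎

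### 4.2. Proof of Proposition 3.1

For $y\in B'_4$ and $r>0$ put
$$a(y,r)=\partial_sV\big(y,g(y)/\lambda+r\big),\qquad q(y,r)=\nabla u\big(y,g(y)+r\big).$$
Lemma 4.1 applies to every choice of $y_\lambda,r_\lambda$. So the following hold uniformly for positive $r$ with $d_*(y)/2\le r\le10$.

- **(a)** Both $a$ and $q$ are bounded, $\nabla_{x'}V(y,g(y)/\lambda+r)=o(1)$, and $|q|^2=a\,q\cdot e+o(1)$.
- **(b)** Both $a$ and $q$ change by $o(1)$ when $r$ changes by a bounded factor. For $r$ bounded below, $a=1+o(1)$ and $q=p+o(1)$.
- **(c)** We have $\omega(\Sigma(y,r))=(a+o(1))|B'_r|$, and the oscillation of $t$ on $\Sigma(y,r)$ is at most $(2|q'|/q_n+o(1))r$.

Consider the uniformly Lipschitz functions
$$G(y)=\inf_{y_1\in B_5'}\big[g(y_1)+2H(d(y_1)+|y-y_1|)\big],\qquad G^*(y)=\inf_{y_1\in B_5'}\big[g(y_1)/\lambda+d(y_1)+|y-y_1|\big].$$
On $B'_4$ they converge uniformly to $\ell$ and $0$ respectively. By (4.1),
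$$Hd_*\le G-g\le3Hd_*,\qquad\tfrac12d_*\le G^*-g/\lambda\le2d_*.$$
Thus (a) and (b) apply throughout the Lipschitz domains
$$D^*=\{|y|<4,\ G^*<s<1\},\qquad D=\{|y|<3,\ G<t<\ell+1\},$$
in which $V$ and $u$, respectively, are harmonic. Let $\sigma^*,\sigma$ be their harmonic measures with pole $X_0=(0,\frac12)$.

*Step 1: $a$ is close to $1$.* Let $f=\partial_sV-1$. Since $V$ is harmonic, $|\nabla f|^2\le n|\nabla\nabla_{x'}V|^2$. Hence $n|\nabla_{x'}V|^2-f^2$ is bounded and subharmonic in $D^*$, and
$$\int f^2d\sigma^*\le f(X_0)^2+n\sup_{D^*}|\nabla_{x'}V|^2=o(1).$$
By Lemma 2.2 and (b), there is $E_1\subset B'_3$ with $|B'_3\setminus E_1|\to0$ such that $a(y,r)=1+o(1)$ uniformly for $y\in E_1$ and $d_*(y)/2\le r\le10$.

*Step 2: $q$ is close to $p$.* By (a), the boundary values of $\nabla u$ on the part of the graph of $G$ over $E_1$ satisfy $|\nabla u|^2-\partial_tu=o(1)$. By (b), the same holds on the top and sides of $D$, outside a set of surface measure $o(1)$. Since $\nabla u$ is bounded, Dahlberg's theorem gives $\int(|\nabla u|^2-\partial_tu)\,d\sigma=o(1)$. The mean value property now yields
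$$\int|\nabla u-p|^2d\sigma=o(1)+\big(\partial_tu-2p\cdot\nabla u+|p|^2\big)(X_0)=o(1)+p\cdot e-|p|^2=o(1).$$
By Lemma 2.2 and (b), there is $E_2\subset E_1\cap B'_1$ with $|B'_1\setminus E_2|\to0$ on which $q(y,r)=p+o(1)$ uniformly in the same range of $r$.

*Step 3: conclusion.* By the weak-type maximal inequality, (G3) holds at all radii for $y$ outside a set of measure $\lesssim\varepsilon$. Remove this set from $E_2$ to obtain $E_3$.

Suppose $y\in E_3$ and $d(y)>0$. Then $(y,r)$ fails to be good for some $r\in[d(y)/2,d(y)]$. But $r\ge d_*(y)/2$ and $|p'|/p_n=|\nabla\ell|$, so (c) and Steps 1 and 2 give (G1) and (G2) at $(y,r)$. This is a contradiction, and so $d=0$ on $E_3$.

Over each point of $E_3$, the set $\Sigma$ thus consists of one cone point. By (G2) these points have $\omega$-measure at least $|E_3|/2\gtrsim1$. Undoing the normalization and using (E1), we get $\omega(\mathcal C\cap B_2)\ge\lambda^{-C}$. This contradicts Assumption 3.2. ∎

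## 5. A square function estimate at flat points

This section proves Theorem 1.2(1). After a linear change of variables, $L_1=\Delta$. Write $\mu=\omega_1$, $u=u_1$ and $\theta(x,r)=r^{1-n}\mu(B(x,r))$. By differentiation of measures and a countable decomposition, it suffices to prove that $\mu$-a.e. point of $F$ is a cone point in the following situation.

**Assumption 5.1.** The set $F\subset\partial\Omega$ is compact. The number $r_0/\delta$ is much smaller than $\delta R_0$ and than the distance from the poles to $\partial\Omega$. After multiplying each $\omega_j$ and its Green function $u_j$ by a constant,
$$\Theta(x,r)\lesssim\delta,\qquad\tfrac12\le\frac{\omega_j(B(x,r))}{\mu(B(x,r))}\le2\qquad\text{for }x\in F,\ r\le r_0/\delta.$$

Implicit constants depend only on $n,M$ and the $A_j$, while $C_F$ may depend on all the data. Sums run over radii $2^{-i}r_0$, $i\ge0$. Put $F_r=\{x\in\partial\Omega:\operatorname{dist}(x,F)\le r\}$.

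Let $x\in F_r$ and $r\le s\le r_0$. Then $\Theta(x,s)\lesssim\delta$ and $\omega_j(B(x,s))\approx\mu(B(x,s))$. By (E3), as $\delta\to0$ the rescalings of $\Omega$ and $u$ at $(x,s)$ approach a half-space and the positive part of a linear function. In particular, for small $\delta$,
$$\theta(x,s)\le(s/r)^{1/2}\theta(x,r). \tag{5.1}$$

### 5.1. Three coefficients

Let $W_K(x,r)=\{X\in\Omega\cap B(x,Kr):\operatorname{dist}(X,\partial\Omega)\ge r/K\}$, with $K=K(n,M)$ large. Define
$$b(x,r)=\frac r{\theta(x,r)}\sup_{W_K(x,r)}|\nabla^2u|,\qquad\beta(x,r)^2=\inf_P\frac1{\mu(B(x,r))}\int_{B(x,r)}\frac{\operatorname{dist}(y,P)^2}{r^2}\,d\mu(y),$$
where $P$ ranges over hyperplanes. Define also
$$\alpha(x,r)=\max_j\sup\Big\{\frac{|\int\varphi\,d\omega_j|}{\mu(B(x,r))}:\operatorname{supp}\varphi\subset B(x,r),\ \operatorname{Lip}\varphi\le\frac1r,\ \int\varphi\,d\mu=0\Big\}.$$
By (E2) we always have $b\lesssim1$. For $x\in F_r$ we have $\beta(x,r)\lesssim\delta$.

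**Lemma 5.2.** $\sum_r\int_{F_r}\alpha(x,r)^2d\mu(x)<\infty$.

*Proof.* Partition $\partial\Omega\setminus F$ into Whitney pieces $Q_i$. Each has diameter $\lesssim\rho_i\approx\operatorname{dist}(Q_i,F)$ and contains a surface ball of radius $\gtrsim\rho_i$. Near $F$, Assumption 5.1 and doubling give $\omega_j(Q_i)\lesssim\mu(Q_i)$. So there
$$\omega_j=f\mu+\sum_i\sigma_i,$$
where $f$ is bounded and $\sigma_i$ is carried by $Q_i$, has integral zero, and has total variation $\lesssim\mu(Q_i)$.

If $x\in F_r$, the pieces meeting $B(x,r)$ have $\rho_i\lesssim r$. Their contribution to $\alpha(x,r)$ is
$$\lesssim\sum_{Q_i\cap B(x,r)\ne\emptyset}\frac{\rho_i}r\,\frac{\mu(Q_i)}{\mu(B(x,r))}\lesssim1.$$
Integrating its square in $x$ and summing in $r$ gives $\lesssim\sum_i\mu(Q_i)$.

For $f\mu$, consider the balls $B$ of radius $2r$ centered on a maximal $r$-separated subset of $\partial\Omega$, for all $r$. Choose any admissible test function $\varphi_B$ for each. If $B,B'$ meet and have radii $r\ge r'$, cancellation gives $|\int\varphi_B\varphi_{B'}d\mu|\lesssim(r'/r)\mu(B')$. Schur's test with weights $\mu(B)^{1/2}$ then shows that
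$$\sum_B\frac1{\mu(B)}\Big|\int f\varphi_B\,d\mu\Big|^2\lesssim\|f\|_{L^2(\mu)}^2.$$
Each $B(x,r)$ lies in one of these balls, so the lemma follows. ∎

**Lemma 5.3.** *For $x\in\partial\Omega$ and $r\le r_0$,*
$$\beta(x,r)^2\lesssim\sum_{s\le r}\frac sr\,\frac1{\mu(B(x,r))}\int_{B(x,r)}b(y,s)^2d\mu(y).$$

*Proof.* Fix $K$ so large that $X_{y,s}$ is joined within $W_K(y,s)$, by paths of length at most $Ks$, to the following points: $X_{y,s/2}$; each $X_{z,s}$ with $|z-y|\le s$; and a point where $u\le u(X_{y,s})/2$. If $b(y,s)$ is below a small constant, the last path shows that $|\nabla u(X_{y,s})|\gtrsim\theta(y,s)$. The same lower bound then holds along the other paths.

Take a sufficiently small $c>0$. If $|\nabla u(X_{y,s})|\ge c\,\theta(y,s)$, let $l_{y,s}$ be the first order Taylor polynomial of $u$ at $X_{y,s}$, divided by the length of its gradient. Otherwise set $l_{y,s}(z)=(z-y)\cdot e_n$. In both cases $|\nabla l_{y,s}|=1$ and $|l_{y,s}|\lesssim s$ on $B(y,2s)$. For $|z-y|\le s$ we have
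$$|l_{y,s}(y)-l_{y,s/2}(y)|+|l_{y,s}(y)-l_{z,s}(y)|\lesssim s\,b(y,s).$$
This follows by integrating $\nabla^2u$ along the paths when $b(y,s)$ is small, and is trivial otherwise. Telescoping gives $|l_{x,r}(y)|\lesssim\sum_{s\le r}s\,b(y,s)$ for $y\in\partial\Omega\cap B(x,r)$. Apply Cauchy–Schwarz and use the hyperplane $\{l_{x,r}=0\}$. ∎

### 5.2. The use of condition (1.1)

The essential point in the next lemma is that $\beta$ appears squared.

**Lemma 5.4.** *There is $N=N(n,M,A_j)$ with the following property. Given $K^*$, if $\delta$ is small, $x\in F_r$ and $X\in W_{K^*}(x,r)$, then*
$$\frac{r^{N-1}|\nabla^Nu(X)|}{\theta(x,r)}\lesssim_{K^*}\sum_{r\le s\le r_0}\frac rs\big(\beta(x,s)^2+\alpha(x,s)\big)+\frac r{r_0}.$$

*Proof.* Normalize so that $r=1$ and $\mu(B(x,1))=1$. In this proof $B_\rho$ means $B(x,\rho)$. Put
$$\mathcal E=\sum_{1\le\rho\le r_0}\rho^{-1}\beta(x,\rho)^2,\qquad\mathcal A=\sum_{1\le\rho\le r_0}\rho^{-1}\alpha(x,\rho).$$
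Fix a dyadic $K_1\ge4K^*$ comparable to $K^*$. We may assume $r_0\ge8K_1$, since otherwise the claim follows from (E2).

*Step 1: the reference plane.* Let $P$ minimize $\beta(x,K_1)$. By flatness and doubling, each $B_\rho$ with $1\le \rho\le r_0$ contains $n$ surface balls in quantitatively general position, each of measure $\approx\mu(B_\rho)$. Chebyshev's inequality on these balls has two consequences. First, $P$ is within $O(\delta)$ of $\partial\Omega$ in $B_{K_1}$, bilaterally. Second, minimizing planes at scales $\rho$ and $2\rho$ differ by $\lesssim\rho(\beta(x,\rho)+\beta(x,2\rho))$ in $B_{2\rho}$.

Choose coordinates with $P=\{y_n=0\}$, $|x|\lesssim\delta$, and $\Omega$ on the upper side. Then $X_n\ge1/(2K^*)$. Condition (1.1) is unaffected by the rotation. There is $D=D(n,M,A_j)\ge1$ such that, for $1\le\rho\le r_0$,
$$\int_{B_\rho}y_n^2\,d\mu\lesssim\rho^D\mathcal E,\qquad\omega_j(B_\rho)+\sup_{B_\rho}u_j\lesssim\rho^D,\qquad\mu(B(y,1))\gtrsim\rho^{-D}\ \ (y\in\partial\Omega\cap B_\rho). \tag{5.2}$$
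Take an integer $N\ge3D+2$.

*Step 2: matching Cauchy data.* Let $\Gamma$ be the fundamental solution of $\Delta$, and let $\Psi(y)=\partial^\gamma\Gamma(X-y)$ with $|\gamma|=N$. Let $\widehat\Psi_0,\widehat\Psi_1$ be the Fourier transforms of $\Psi$ and $\partial_n\Psi$ on $P$. Each is $e^{-X_n|\xi|-iX'\cdot\xi}$ times a homogeneous function, smooth off the origin, of degree $N-1$ and $N$ respectively.

For $\xi\in\mathbb R^{n-1}\setminus\{0\}$, let $\tau_j(\xi)$ be the number with positive real part for which $e^{i\xi\cdot y'-\tau_jy_n}$ is annihilated by $L_j$. It is smooth and homogeneous of degree one. If all the $\tau_j(\xi)$ agreed, then $(i\xi,-\tau_1)$ would violate (1.1). By compactness,
$$Q(\xi):=\sum_j|\tau_j-\tau_1|^2\approx|\xi|^2,$$
uniformly in the rotation. Define
$$m_j=-\frac{\overline{\tau_j-\tau_1}}Q\big(\widehat\Psi_1+\tau_1\widehat\Psi_0\big)\quad(j\ge2),\qquad m_1=\widehat\Psi_0-\sum_{j\ge2}m_j.$$
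Then $\sum m_j=\widehat\Psi_0$ and $-\sum\tau_jm_j=\widehat\Psi_1$. For a small $c_0=c_0(K^*,A_j)\le 1/(4K^*)$, the functions
$$\varphi_j(y)=(2\pi)^{1-n}\int e^{i\xi\cdot y'-\tau_j(\xi)y_n}m_j(\xi)\,d\xi$$
solve $L_j\varphi_j=0$ in $\{y_n>-2c_0\}$. A dyadic decomposition in $\xi$ and integration by parts give $|\nabla^i\varphi_j(y)|\lesssim(1+|y|)^{2-n-N}$ for $i\le2$ and $y_n\ge-c_0$. The functions $\Psi$ and $\sum\varphi_j$ have the same Cauchy data on $P$, so
$$\Big|\Psi-\sum_j\varphi_j\Big|\lesssim y_n^2(1+|y|)^{-N}\qquad\text{for }|y_n|\le c_0. \tag{5.3}$$

*Step 3: localization.* Let $R\in[K_1,r_0/4]$ be the largest dyadic radius for which $\partial\Omega\cap B_R\subset\{|y_n|\le c_0/2\}$. It exists when $\delta$ is small. By connectedness, the part of $B_R$ below this slab lies in $\Omega^e$.

Either $R\approx r_0$, or some $y\in\partial\Omega\cap B_{2R}$ has $|y_n|>c_0/2$. In the second case, (5.2) and doubling give $R^{-D}\lesssim\int_{B_{4R}}y_n^2d\mu\lesssim R^D\mathcal E$. In both cases
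$$R^{-2D}\lesssim\mathcal E+r_0^{-1}. \tag{5.4}$$
Let $\chi$ be a standard cutoff for $B_{R/2}$, supported in $B_R$. Green's formula and (5.2) give
$$|\partial^\gamma u(X)|\le\Big|\int\chi\Psi\,d\mu\Big|+CR^{-2D},\qquad\Big|\int\chi\varphi_j\,d\omega_j\Big|=\Big|\int u_jL_j(\chi\varphi_j)\Big|\lesssim R^{-2D}. \tag{5.5}$$
By (5.2) and (5.3), $\int\chi|\Psi-\sum\varphi_j|\,d\mu\lesssim\mathcal E$.

It remains to pass from $\omega_j$ to $\mu$. Let $\psi_\rho$ be a standard bump function on $B_\rho$, and put $c_j(\rho)=\int\psi_\rho d\omega_j/\int\psi_\rho d\mu\approx1$. Suppose $\varphi$ is supported in $B_\rho$ with $\operatorname{Lip}\varphi\le1/\rho$. Subtracting a multiple of $\psi_\rho$ shows that
$$\Big|\int\varphi\,d(\omega_j-c_j(\rho)\mu)\Big|\lesssim\alpha(x,\rho)\,\mu(B_\rho).$$
In particular $|c_j(\rho)-c_j(\rho/2)|\lesssim\alpha(x,\rho)$. Cut $\chi\varphi_j$ off below $y_n=-c_0/2$ and split it over dyadic annuli. Its decay then gives
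$$\Big|\int\chi\varphi_j\,d(\omega_j-c_j(1)\mu)\Big|\lesssim\mathcal A.$$
Together with (5.4) and (5.5), this yields $|\partial^\gamma u(X)|\lesssim\mathcal E+\mathcal A+r_0^{-1}$. ∎

**Proposition 5.5.** *If $\delta$ is small, then $\sum_r\int_{F_r}b(x,r)^2d\mu(x)<\infty$.*

*Proof.* Let $x\in F_r$ and $X\in W_K(x,r)$. Join $X$ to $X_{x,r_0}$ by consecutive arcs $\Gamma_s\subset W_{K^*}(x,s)$ of length $\lesssim s$, for $r\le s\le r_0$. Here $K^*=K^*(n,M)$. Integrate $N-2$ times along this curve, using (E2) at the scale $r_0$. This gives
$$|\nabla^2u(X)|\lesssim\frac{\theta(x,r_0)}{r_0}+\sum_{r\le s\le r_0}s^{N-2}\sup_{\Gamma_s}|\nabla^Nu|.$$
By (5.1) and Lemma 5.4,
$$b(x,r)\lesssim\sum_{r\le s\le r_0}\Big(\frac rs\Big)^{1/2}\big(\beta(x,s)^2+\alpha(x,s)\big)+\Big(\frac r{r_0}\Big)^{1/2}.$$
Fix a small radius $r_*$ and let $I=\sum_{r\ge r_*}\int_{F_r}b(x,r)^2d\mu$, which is finite. Square the last estimate and sum. Since $\beta\lesssim\delta$, Lemma 5.2 gives
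$$I\lesssim\delta^2\sum_{r\ge r_*}\int_{F_r}\beta(x,r)^2d\mu+C_F.$$
By Lemma 5.3 and Fubini's theorem, the sum on the right is
$$\lesssim\sum_{r\ge r_*}\sum_{s\le r}\frac sr\int_{F_{2r}}b(y,s)^2d\mu(y).$$
The terms with $s\ge r_*$ and $y\in F_s$ contribute $\lesssim I$. In the others use $b\lesssim1$. The sum of $s/r$ over $s<r_*\le r$ is bounded, and so is the sum over $s<\operatorname{dist}(y,F)\le2r$ for each $y$. Hence $I\le C\delta^2I+C_F$, with $C_F$ independent of $r_*$. Absorb the first term and let $r_*\to0$. ∎

### 5.3. Proof of Theorem 1.2(1)

Write $d_\Omega=\operatorname{dist}(\cdot,\partial\Omega)$. Choose a smooth $\chi:\Omega\to[0,1]$ with $|\nabla^i\chi|\lesssim d_\Omega^{-i}$ for $i\le2$, such that

- $\chi=1$ where $\operatorname{dist}(\cdot,F)\le\min\{2d_\Omega,r_0/4\}$;
- $\chi=0$ where $\operatorname{dist}(\cdot,F)\ge\min\{3d_\Omega,r_0/2\}$.

On the support of $\chi$, flatness gives $|\nabla u|\approx u/d_\Omega$. Set $\mathbf n=\chi\nabla u/|\nabla u|$. Since $\nabla u$ is harmonic,
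$$|\Delta\mathbf n|\lesssim\chi\frac{|\nabla^2u|^2}{|\nabla u|^2}+d_\Omega^{-2}\mathbf 1_{\operatorname{supp}\nabla\chi}.$$
The first term is integrable against $u$, by (E2) and Proposition 5.5. For the second, consider a small Whitney cube of size $r$ meeting $\operatorname{supp}\nabla\chi$. It contributes $\lesssim\mu(B)$, where $B$ is a nearby surface ball of radius $\approx r$ at distance $\approx r$ from $F$. These balls have bounded overlap. Hence $\int u|\Delta\mathbf n|<\infty$.

Each component of $\mathbf n$ is therefore a bounded harmonic function plus a difference of Green potentials. By the Fatou–Naïm–Doob theorem [AG, Chapter 9], $\mathbf n$ has a minimal fine limit at $\mu$-a.e. boundary point. Here the Martin boundary is $\partial\Omega$ [JK]. A sequence of balls $B(X_i,c\,d_\Omega(X_i))$ converging non-tangentially to $x$ is not minimally thin at $x$, and $|\nabla\mathbf n|\lesssim1/d_\Omega$. So these limits are non-tangential.

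For $x\in F$, let $\nu_r$ be the inner normal of a plane realizing $\Theta(x,r)$. If $\delta$ is small, then $|\mathbf n(x+r\nu_r)-\nu_r|<1/100$ for all small $r$. At a point where $\mathbf n$ has a non-tangential limit, $\nu_r$ thus stays within $1/50$ of a fixed vector as $r\to0$. Such a point is a cone point. ∎

## 6. Proofs of the main theorems

*Proof of Theorem 1.2(2).* Let $\zeta=a+ib$ be a common zero. The vectors $a,b$ are independent, because the $A_j$ are positive definite. For each $j$ we have $A_ja\cdot a=A_jb\cdot b$ and $A_ja\cdot b=0$. So the quadratic forms $A_j$ are proportional on the plane $\Pi=\operatorname{span}(a,b)$. On functions invariant along $\Pi^\perp$, all the $L_j$ are therefore multiples of one planar operator $L$.

Let $U\subset\Pi$ be a von Koch snowflake domain built on a triangle of unit size, with a small angle $\vartheta$. Let $\Omega$ be the product of $U$ with the unit ball of $\Pi^\perp$ (take $\Omega=U$ if $n=2$). Its NTA constant depends only on $n$.

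Let $E$ be a small surface ball away from the three initial vertices and from the boundary of the unit ball. On $E$ we have $\Theta(x,r)\approx\vartheta$ for all small $r$. By Lemma 2.1, $\omega_j(E\cap\mathcal C)=0$.

The Green function of $L$ in $U$, extended constantly along $\Pi^\perp$, solves every equation $L_jf=0$ in $\Omega$ near $E$. By the boundary Harnack principle and (E2), each $\omega_j$ is comparable on $E$ to the product of the $L$-elliptic measure of $U$ with Lebesgue measure on $\Pi^\perp$. ∎

*Proof of Theorem 1.1.* Item 1 is Lemma 2.1. Optimality follows from Theorem 1.2(2), since $n-1$ homogeneous quadratic equations have a common non-zero solution in $\mathbb C^n$.

For item 2, we first claim that there is $\kappa=\kappa(n,M)>0$ with the following property. If, for all small $r$, the domain is $\kappa$-transversal in $B(x,r)$ to none of $e_1,\dots,e_{n-1}$, then $x\in\mathcal C$.

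To see this, take any sequence of such points and domains with $\kappa\to0$, and rescale at sufficiently small radii. In the limit, no line parallel to one of $e_1,\dots,e_{n-1}$ meets both $\Omega_\infty$ and $\Omega_\infty^e$. Hence $\Omega_\infty=\mathbb R^{n-1}\times J$. By connectedness and the corkscrew condition, $J$ is a half-line with endpoint $0$. So if $\kappa$ is small, then for all small $r$ the set $\partial\Omega\cap B(x,r)$ lies in $\{|y_n-x_n|<r/10\}$, and the two remaining caps lie in $\Omega$ and $\Omega^e$. This proves the claim.

Take $\lambda_0$ from Proposition 3.1 for this $\kappa$, and fix $\lambda\geq\lambda_0$. Let $h_j$ be the density of the absolutely continuous part of $\omega_j$ with respect to $\omega_0$. Put
$$E=\{h_1>0,\dots,h_{n-1}>0\}\setminus\mathcal C.$$
At $\omega_0$-a.e. $x\in E$, differentiation of measures gives
$$\big|\omega_0-h_j(x)^{-1}\omega_j\big|(B(x,r))+\omega_0(\mathcal C\cap B(x,r))=o\big(\omega_0(B(x,r))\big)$$
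for every $j$. Since $x\notin\mathcal C$, the claim provides some $j$ and radii $r\to0$ at which $\Omega$ is $\kappa$-transversal to $e_j$. By (E1), the rescalings at these radii eventually satisfy the hypotheses of Proposition 3.1, with $e=e_j$, but not its conclusion. Hence $\omega_0(E)=0$.

Let $N$ be an $\omega_0$-null set carrying the singular parts of all the $\omega_j$. For $j\ge1$, let $S_j$ consist of the points outside $\mathcal C\cup N$ at which $j$ is the first index with $h_j=0$. Let $S_0$ be the rest of $\partial\Omega\setminus\mathcal C$. Then $S_0\subset N\cup E$, and item 2 follows. ∎

*Proof of Theorem 1.3.* We may assume $L_1=\Delta$. Two non-proportional forms in the plane satisfy (1.1). By Lemma 2.1 and Theorem 1.2(1), it suffices to show that $\Theta(x,r)\to0$ at every point $x$ where
$$|\omega_2-h\omega_1|(B(x,r))=o(\omega_1(B(x,r)))\quad\text{for some }h\in(0,\infty).$$

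Any blow-up at such a point is an unbounded quasidisc $\Omega_\infty$, on which the limiting Green functions can be normalized so that $\Delta u_1=L_2u_2=\mu$. Choose an orientation preserving linear map $Tz=\alpha z+\beta\bar z$ which turns $L_2$ into a multiple of $\Delta$. Since $A_2$ is not a multiple of the identity, $\beta\ne0$.

Let $\Phi,\Psi$ map the upper half-plane conformally onto $\Omega_\infty$ and $T\Omega_\infty$, fixing $0$ and $\infty$. The functions $u_1$ and $u_2\circ T^{-1}$ are multiples of $\operatorname{Im}\Phi^{-1}$ and $\operatorname{Im}\Psi^{-1}$. After dilating the half-plane, we have $\mu=\Phi_\#dx$ and $T_\#\mu=\Psi_\#dx$. So $\Psi^{-1}\circ T\circ\Phi$ is an increasing homeomorphism of $\mathbb R$ which fixes $0$ and preserves length. It is the identity, and therefore
$$\overline\Phi=(\Psi-\alpha\Phi)/\beta\quad\text{on }\mathbb R.$$
The right side is holomorphic in the upper half-plane, so $\Phi$ extends by reflection to an entire function. Both $\Phi$ and $\Psi$ have quasiconformal extensions to the plane, and hence polynomial growth. Thus $\Phi$ is a polynomial.

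Univalence in a half-plane forces its degree to be at most two. Degree two would give $\Omega_\infty^e$ zero density at infinity, contrary to the corkscrew condition. Hence $\Phi$ is linear and $\Omega_\infty$ is a half-plane. This holds for every blow-up, so $\Theta(x,r)\to0$. ∎

## References

[ADT] J. Azzam, G. David, T. Toro, *Wasserstein distance and the rectifiability of doubling measures: part I*, Math. Ann. 364 (2016).

[AG] D. Armitage, S. Gardiner, *Classical Potential Theory*, Springer, 2001.

[AHM+] J. Azzam, S. Hofmann, J. M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa, A. Volberg, *Rectifiability of harmonic measure*, Geom. Funct. Anal. 26 (2016).

[AHMT] M. Akman, S. Hofmann, J. M. Martell, T. Toro, *Perturbation of elliptic operators in 1-sided NTA domains satisfying the capacity density condition*, arXiv:1901.08261.

[AM] J. Azzam, M. Mourgoglou, *Tangent measures of elliptic measure and applications*, Anal. PDE 12 (2019).

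[AMT] J. Azzam, M. Mourgoglou, X. Tolsa, *Mutual absolute continuity of interior and exterior harmonic measure implies rectifiability*, Comm. Pure Appl. Math. 70 (2017).

[AMTV] J. Azzam, M. Mourgoglou, X. Tolsa, A. Volberg, *On a two-phase problem for harmonic measure in general domains*, Amer. J. Math. 141 (2019).

[Bi] C. Bishop, *Some questions concerning harmonic measure*, IMA Vol. Math. Appl. 42, Springer, 1992.

[Ca] L. Caffarelli, *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998).

[CS] L. Caffarelli, S. Salsa, *A Geometric Approach to Free Boundary Problems*, AMS, 2005.

[Da] B. Dahlberg, *Estimates of harmonic measure*, Arch. Rational Mech. Anal. 65 (1977).

[FKP] R. Fefferman, C. Kenig, J. Pipher, *The theory of weights and the Dirichlet problem for elliptic equations*, Ann. of Math. 134 (1991).

[GS] M. Goering, A. Skorobogatova, *On the geometric properties of multi-operator two-phase elliptic measure*, arXiv:2509.04189.

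[JK] D. Jerison, C. Kenig, *Boundary behavior of harmonic functions in non-tangentially accessible domains*, Adv. Math. 46 (1982).

[KPT] C. Kenig, D. Preiss, T. Toro, *Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions*, J. Amer. Math. Soc. 22 (2009).

[KT] C. Kenig, T. Toro, *Free boundary regularity below the continuous threshold: 2-phase problems*, J. Reine Angew. Math. 596 (2006).

[MMP] A. Merlo, M. Mourgoglou, C. Puliatti, *Layer potentials for elliptic operators with DMO-type coefficients: big pieces Tb theorem, quantitative rectifiability, and free boundary problems*, arXiv:2505.23478.

[Or] T. Orponen, *Absolute continuity and α-numbers on the real line*, Anal. PDE 12 (2019).

[PSU] A. Petrosyan, H. Shahgholian, N. Uraltseva, *Regularity of Free Boundaries in Obstacle-Type Problems*, AMS, 2012.

[Sm] K. T. Smith, *Formulas to represent functions by their derivatives*, Math. Ann. 188 (1970).

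[To] X. Tolsa, *Principal values for Riesz transforms and rectifiability*, J. Funct. Anal. 254 (2008).

[We] G. Weiss, *A homogeneity improvement approach to the obstacle problem*, Invent. Math. 138 (1999).

[Wi] M. Wilson, *The intrinsic square function*, Rev. Mat. Iberoam. 23 (2007).

[Wo] T. Wolff, *Counterexamples with harmonic gradients in $\mathbb R^3$*, in Essays on Fourier Analysis in Honor of Elias M. Stein, Princeton, 1995.
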